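\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemm}{Lemma}
\newtheorem{coro}{Corollary}
\newtheorem{defn}{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathbb L}
\newcommand{\X}{{\cal X}}
\newcommand{\W}{{\cal W}}
\newcommand{\DD}{{\cal D}}
\newcommand{\NN}{{\cal N}}
\newcommand{\Var}{{\rm Var}}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}

\title{\bf Phase coexistence for Gibbs point processes with a smooth radial pair potential of finite range}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\footnotetext{{\em 2020 Mathematics Subject Classification.} Primary 60G55, 82B26; secondary 82B21, 52C25.}
\footnotetext{{\em Key words and phrases.} Gibbs point processes, pair potentials, first order phase transition, Widom--Rowlinson model, Pirogov--Sinai theory.}

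\begin{abstract}
Given any $d\ge2$, we construct a smooth, compactly supported, radial and superstable pair potential on $\R^d$ for which the system of identical, unmarked particles has a first order phase transition at every sufficiently low temperature. At a critical activity the pressure is not differentiable, and there are ergodic Gibbs point processes with different intensities. The same construction gives potentials with any prescribed finite number of coexisting phases, and potentials whose canonical free energy is not differentiable in the temperature, throughout an interval of densities. As an application we show that the limit theory for geometric functionals of Gibbs point processes, known at small activity, does not extend to all activities, even for radial pair potentials of finite range.
\end{abstract}

\section{Introduction}

A classical fluid of identical particles, and equally a pairwise interaction model in spatial statistics, is specified by an energy
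\begin{equation}\label{H}
H(\X):=\sum_{\{x,y\}\subset\X}\phi(|x-y|),\qquad \X\subset\R^d\ \text{finite},
\end{equation}
and by the weights $z^{|\X|}e^{-\beta H(\X)}$. When the activity $z$ is small there is a single infinite volume Gibbs point process, and it is weakly dependent. In this regime Schreiber and Yukich \cite{SY} proved laws of large numbers, variance asymptotics and central limit theorems for stabilizing geometric functionals. For the current range of normal approximation and of uniqueness see \cite{HOS} and \cite{GJ}.

Smallness conditions are imposed because a phase transition is expected at larger $z$. For energies (\ref{H}) of finite range this expectation has, to our knowledge, never been confirmed, not even for one specially designed $\phi$. The existence of a continuum phase transition is among the problems listed by Simon \cite{Si}; see \cite{De,DR,HJLP} for recent accounts.

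Each of the known examples gives up one feature of the model. The Widom--Rowlinson and continuum Potts models \cite{Ru71,BKL,CCK,GH} have several species. The one-species models of Lebowitz, Mazel and Presutti \cite{LMP} and of Dereudre and Renaud-Chan \cite{DR} have many-body interactions. The pair interaction of He, Jauslin, Lebowitz and Peled \cite{HJLP} is tied to a fixed grid of boxes. Bowen, Michelen and Perkins \cite{BMP} treat hard spheres, but in the hyperbolic plane. Finally, there are examples with slowly decaying pair potentials: on the line, due to Johansson \cite{Jo}, and in $\R^3$, in the recent preprint \cite{OA}, where $|\phi(s)|\le Cs^{-3-1/32}$.

We show that none of these concessions is needed. Theorems \ref{main}--\ref{temp} give phase transitions in every dimension $d\ge2$ for a single species with a smooth radial pair potential of finite range.

The idea is to let the particles manufacture their own species. Narrow wells of $\phi$ at short distances make the particles bind, at low temperature, into small rigid molecules of two prescribed shapes. At longer distances $\phi$ vanishes, except on many thin repulsive shells. One molecule is a coarse net of a small ball, and the other is a fine net of a much smaller ball. The difference set of two {\em unlike} molecules is then a fine net of the larger ball, so it meets a shell whatever their orientations. The difference set of two {\em like} molecules is either too sparse or too small, and almost always misses the shells. The gas of molecules is thus a small perturbation of the Widom--Rowlinson model, and a contour argument applies.

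That a dilute cold gas behaves as an ideal mixture of bound clusters is a familiar principle \cite{Fe,JKM}. Our rigidity lemma is of the type found in \cite{BK,GTT}. The contour argument is a short form of Pirogov--Sinai theory \cite{PS}, using the truncated weights of Zahradn\'\i k \cite{Za} and allowing signed weights as in \cite{BI}. The new ingredient is the pair potential which simulates the mixture.

\section{Gibbs point processes and their pair potentials}

\subsection{Pressure and infinite volume limits}

Throughout, $d\ge2$ and $Q_\la$ is the centered cube of volume $\la$. We write $\LL$ for the Lebesgue--Poisson measure on finite subsets of $\R^d$, that is,
$$\int F\,d\LL=\sum_{n\ge0}\frac1{n!}\int F(\{x_1,\dots,x_n\})\,dx_1\cdots dx_n .$$

\begin{defn}
A potential $\phi:[0,\infty)\to\R\cup\{+\infty\}$ is {\em admissible} if it is measurable, bounded below, zero outside a bounded set, and superstable. The last condition means that for some $c,C,D>0$ we have $H(\X)\ge c\,\pi(\X)-C|\X|$ for all finite $\X$, where $\pi(\X)$ counts the pairs of $\X$ at distance at most $D$. We call $\phi$ {\em smooth} if $x\mapsto\phi(|x|)$ belongs to $C_c^\infty(\R^d)$.
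\end{defn}

A point process is {\em Gibbs} with parameters $(\beta,z)$ if, for every bounded Borel set $A$, its conditional law in $A$ given the configuration ${\cal Y}$ outside $A$ has $\LL$-density proportional to
$$z^{|\X|}\exp\Big(-\beta H(\X)-\beta\sum_{x\in\X,\,y\in{\cal Y}}\phi(|x-y|)\Big).$$
Stationary Gibbs processes are mixtures of ergodic ones. For admissible $\phi$ the pressure and the canonical free energy
\begin{align*}
p(\beta,z)&:=\lim_{\la\to\infty}\frac1\la\log\int_{\X\subset Q_\la}z^{|\X|}e^{-\beta H(\X)}\,d\LL,\\
f(\beta,\rho)&:=-\lim_{\la\to\infty}\frac1{\beta\la}\log\int_{\X\subset Q_\la,\ |\X|=\lfloor\rho\la\rfloor}e^{-\beta H(\X)}\,d\LL
\end{align*}
exist, $p$ is convex in $(\beta,\log z)$, and for densities $\rho$ below close packing
\begin{equation}\label{ens}
-\beta f(\beta,\rho)=\inf_{z>0}\,[\,p(\beta,z)-\rho\log z\,].
\end{equation}
See \cite[Chapter 3]{Ru69} and \cite{Ru70}. The following consequence of \cite{Ru70} is standard.

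\begin{prop}\label{tangent}
Let $\phi$ be admissible. Let $W_1,\dots,W_q$ be bounded measurable functions of compact support, and put $B_\si(\X):=\sum_{\{x,y\}\subset\X}W_\si(|x-y|)$. Consider the pressure of the weights $\exp(-\beta H+t_0|\X|+\sum_\si t_\si B_\si)$ as a function of $(t_0,\dots,t_q)$. Each of its subgradients at $(\log z,0,\dots,0)$ is the vector of means per unit volume of $|\X|,B_1,\dots,B_q$ under some stationary Gibbs process with parameters $(\beta,z)$.
\end{prop}

{\em Proof.} The subdifferential is the convex hull of the limits of gradients at points of differentiability \cite[Theorem 25.6]{Ro}, and Gibbs laws form a convex set. So it suffices to treat one such limit. At a point of differentiability, the finite volume means converge to the gradient. Take a diagonal sequence of parameters and cubes, and average the finite volume laws over translations. By \cite{Ru70} their $n$-point correlation functions are bounded by $C^n$, with $C$ independent of the cube and locally uniform in the parameters. A subsequence therefore converges, together with its correlation functions, to a stationary Gibbs process. \qed

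\subsection{Templates}

Put $R:=2\sqrt d$ and let $B(t)$ be the closed ball of radius $t$ about the origin. A finite set is a {\em $\delta$-copy} of $T$ if it lies within Hausdorff distance $\delta$ of an isometric image of $T$.

\begin{lemm}\label{templ}
Let $q\ge2$ and $\eta>0$. There exist $D\in(0,1/10)$, $\delta>0$, finite sets $T_1,\dots,T_q\subset\R^d$ of diameter less than $D$, and compact sets $S'\subset S\subset[0,R+2]$, where $S$ contains $[0,3D]$ and a neighborhood of $S'$ in $[0,\infty)$, with the following properties.
\begin{itemize}
\item[(a)] If $m,m'$ are $\delta$-copies of two different templates and their centroids are at distance at most $R$, then $|x-x'|\in S'$ for some $x\in m$, $x'\in m'$.
\item[(b)] If $m,m'$ are $\delta$-copies of the same template, then the set of $y\in\R^d$ such that $|x+y-x'|\in S$ for some $x\in m$, $x'\in m'$ has volume at most $\eta$.
\item[(c)] The numbers $n_\si:=|T_\si|$ satisfy $n_\si\ge d+3$, and $n_q\ge2n_\si$ for $\si<q$. The coordinates of all the points of all the templates are algebraically independent over $\mathbb Q$.
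\end{itemize}
\end{lemm}

{\em Proof.} Let $S(\ell,t)$ be the set of $s\ge0$ within distance $t$ of one of the numbers $j\ell\le R+1$, $j=0,1,\dots$. For $\ell,t\le1$ the set $\{y:|y|\in S(\ell,t)\}$ has volume at most $C_dt/\ell$. Hence, if each of $m,m'$ is covered by $N$ balls of radius $t'$, and $t+2t'\le1$, then
\begin{equation}\label{sparse}
{\rm vol}\{y:\ |x+y-x'|\in S(\ell,t)\text{ for some }x\in m,\ x'\in m'\}\le C_dN^2\,\frac{t+2t'}{\ell}.
\end{equation}

List the unordered pairs of indices as $\{\si_k,\si_k'\}$, $1\le k\le\bar k$, and put $\eta':=\eta/(\bar k+1)$. Choose $\ell_1<1/30$ with ${\rm vol}\,B(13\ell_1)\le\eta'$, and set $D:=3\ell_1$. Start with empty templates. At step $k$ the scale $\ell_k$ is given, and some number $N$ of points has been placed. Proceed as follows.
\begin{itemize}
\item Choose $w_k<\ell_k$ with $8C_d(N+1)^2w_k\le\eta'\ell_k$. Add to $T_{\si_k}$ a finite set $A_k\subset B(\ell_k)$ which is $w_k$-dense in $B(\ell_k)$.
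\item Choose $\ell_{k+1}<w_k$ with $8C_d(N+|A_k|+1)^2\ell_{k+1}\le\eta'\ell_k$. Add to $T_{\si_k'}$ a finite set $A_k'\subset B(w_k)$ which is $\ell_{k+1}$-dense in $B(w_k)$.
\end{itemize}
After the last step put $2\delta:=\ell_{\bar k+1}$, and add points of $B(2\delta)$ to obtain the cardinalities in (c). All points added after step $k$ lie in $B(\ell_{k+1})$. Define
$$S':=\bigcup_kS(\ell_k,3\ell_{k+1}),\qquad S:=[0,3D]\cup\bigcup_kS(\ell_k,4\ell_{k+1}).$$
We verify (a) and (b) for $2\delta$-copies. Moving each point by less than $\delta/2$ then gives algebraic independence, keeps the diameters below $D$, and preserves (a) and (b) for $\delta$-copies.

For (a), let $m$ and $m'$ approximate $o+OT_{\si_k}$ and $o'+O'T_{\si_k'}$, with $O,O'$ orthogonal. Then $|o-o'|\le R+4\ell_1\le R+1$. Choose $y\in B(\ell_k)$ with $|o-o'+y|=j\ell_k\le R+1$ for an integer $j$. There is $a\in OA_k$ with $|a-y|\le w_k$, and then $a'\in O'A_k'$ with $|a-y-a'|\le\ell_{k+1}$. Thus $|(o+a)-(o'+a')|$ is within $\ell_{k+1}$ of $j\ell_k$. Passing to the nearest points of $m$ and $m'$ costs at most $2\ell_{k+1}$.

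For (b), the interval $[0,3D]$ contributes at most ${\rm vol}\,B(3D+4\ell_1)\le\eta'$. Fix $k$, and let $N$ be as in step $k$. A copy of $T_{\si_k'}$ is covered by $N+1$ balls of radius $2w_k$. A copy of any other template is covered by $N+|A_k|+1$ balls of radius $2\ell_{k+1}$. In both cases (\ref{sparse}) bounds the contribution of $S(\ell_k,4\ell_{k+1})$ by $\eta'$. \qed

\subsection{Rigidity and molecules}

Let $\DD_\si$ be the set of distances between points of $T_\si$. By (c), each number in $\bigcup_\si\DD_\si$ comes from exactly one pair in one template.

\begin{lemm}\label{rigid}
Suppose that $|\X|\ge d+2$ and that all distances in $\X$ belong to $\bigcup_\si\DD_\si$. Then they all belong to a single $\DD_\si$, and $|\X|\le n_\si$. If $|\X|=n_\si$, then $\X$ is congruent to $T_\si$.
\end{lemm}

{\em Proof.} Take $d+2$ points of $\X$. Let $G$ be the graph whose edges are the template pairs having a length which occurs among these points. It has at most $\binom{d+2}2$ edges. The Cayley--Menger determinant of the $d+2$ points vanishes. This is a polynomial relation with integer coefficients among the squared edge lengths of $G$. It is nontrivial, because setting all variables equal to $1$ gives the determinant of a regular $(d+1)$-simplex.

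By (c), the squared edge lengths are therefore algebraically dependent as polynomials in the coordinates. So their gradients at the template configuration satisfy a nontrivial linear relation. The edges with nonzero coefficients form a graph of minimum degree at least $d+1$, since any $d$ or fewer edge vectors at a vertex are linearly independent. Such a graph has at least $\binom{d+2}2$ edges, with equality only for the complete graph on $d+2$ vertices. Hence $G$ is this complete graph. In particular it lies in one template, and the $\binom{d+2}2$ distances are distinct.

Since $d+2\ge4$, any two pairs of $\X$ lie in a common $(d+2)$-subset. Thus all distances of $\X$ are distinct and lie in one $\DD_\si$, which gives $|\X|\le n_\si$.

Suppose $|\X|=n_\si$. Matching lengths gives a bijection from the pairs of $\X$ to the pairs of $T_\si$, and it maps complete graphs on $d+2$ vertices to complete graphs. As $n_\si\ge d+3$, a triangle is the intersection of the complete graphs on $d+2$ vertices containing it. So triangles go to triangles, and intersecting pairs go to intersecting pairs. The $n_\si-1\ge4$ pairs containing a point $x$ are therefore mapped to pairs with a common point $\iota(x)$. The map $\iota:\X\to T_\si$ is a bijection which preserves distances. \qed

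Write $\W_\si(\epsilon):=\{s:{\rm dist}(s,\DD_\si)\le\epsilon\}$. Fix $\epsilon_0>0$ so small that the sets $\W_\si:=\W_\si(\epsilon_0)$ are disjoint, their union $\W$ lies in $(0,D)$, and the following holds.
\begin{quote}
(R) If $|\X|\ge d+2$ and all distances in $\X$ belong to $\W$, then they belong to a single $\W_\si$, and $|\X|\le n_\si$. If $|\X|=n_\si$, then $\X$ is a $\delta$-copy of $T_\si$.
\end{quote}
This is possible by Lemma \ref{rigid} and compactness, because the sets in question have bounded diameter and are uniformly separated.

\begin{defn}
A {\em molecule of type $\si$} is a set of $n_\si$ points all of whose distances belong to $\W_\si$. The {\em clusters} of a configuration are its connected components when points at distance at most $D$ are joined.
\end{defn}

\subsection{The potential}\label{pot}

The construction depends on $q\ge2$, on a large number $K$, and on real numbers $\theta_1^*,\dots,\theta_q^*$. Apply Lemma \ref{templ} with $\eta:=e^{-2K}$.

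For $0<\epsilon<\epsilon_0$, let $v_\si(\epsilon)$ be the $\LL$-measure of the molecules of type $\si$ which have centroid in $[0,1)^d$ and all distances in $\W_\si(\epsilon)$. This function is positive and continuous, and it tends to $0$ as $\epsilon\to0$. Taking $\theta_0^*$ large, we can therefore choose widths $\epsilon_\si<\epsilon_0$ with
\begin{equation}\label{tune}
v_\si(\epsilon_\si)\exp(n_\si\theta_0^*+\theta_\si^*)=K,\qquad 1\le\si\le q.
\end{equation}
Put $e_\si:=2/(n_\si-1)$. Let $M\ge1$ be as in Lemma \ref{energy} below, and let $\phi$ be any smooth potential such that
\begin{itemize}
\item[(P1)] $\phi\ge-e_\si$ on $\W_\si$, with equality exactly on $\W_\si(\epsilon_\si)$;
\item[(P2)] $\phi\ge M$ on $[0,2D]\setminus\W$;
\item[(P3)] on $(D,\infty)$ we have $\phi\ge0$, $\phi\ge1$ on $S'$, and $\phi=0$ outside $S$.
\end{itemize}
Everything below remains valid if $\phi$ is redefined as $+\infty$ on $[0,s_0/2]$, where $s_0:=\min\W$. We call this the {\em hard core version}.

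Since $\binom{n_\si}2e_\si=n_\si$, every molecule satisfies $H(m)+|m|\ge0$, and equality is attained. All other clusters have strictly larger energy per particle.

\begin{lemm}\label{energy}
There are $M\ge1$ and $c>0$, depending only on the templates, $D$ and $\epsilon_0$, such that every cluster $\X$ which is not a molecule satisfies
\begin{equation}\label{gap}
H(\X)+|\X|\ge c\,(|\X|+\pi(\X)).
\end{equation}
\end{lemm}

{\em Proof.} Call a pair {\em bad} if its distance lies in $[0,2D]\setminus\W$, and let $b$ be the number of bad pairs.

Suppose $b=0$. No distance lies in $(D,2D]$, so by connectedness all distances are at most $D$, and hence lie in $\W$. Put $k:=|\X|$. If $k\ge d+2$, then (R) shows that the distances lie in one $\W_\si$ with $k<n_\si$. If $k\le d+1$, let $\si$ minimize $n_\si$; again $k<n_\si$. In both cases
$$H(\X)+k\ge k\Big(1-\frac{k-1}{n_\si-1}\Big)\ge\frac k{n_q},\qquad \pi(\X)\le n_qk,$$
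which gives (\ref{gap}).

Suppose $b\ge1$. Every $x\in\X$ is within $2D$ of an endpoint of a bad pair. Otherwise no point of $\X$ would be at a distance in $(D,2D]$ from $x$, connectedness would put all of $\X$ within $D$ of $x$, and $b$ would vanish. The points belonging to no bad pair are $s_0$-separated. Hence $|\X|\le C'b$. Now divide space into congruent cubes of diameter less than $s_0$, with occupation numbers $k_j$. Then $\sum_j\binom{k_j}2\le b$, so $\pi(\X)\le C''\sum_jk_j^2\le C''(|\X|+2b)$. Thus $|\X|+\pi(\X)\le C_1b$, with $C_1\ge1$ independent of $M$. Since $H(\X)\ge Mb-\pi(\X)$, the choice $M=2C_1$ gives (\ref{gap}). \qed

Different clusters interact repulsively. It follows that $H(\X)+|\X|\ge0$ and $H(\X)\ge c\,\pi(\X)-(1+cn_q)|\X|$ for every finite $\X$. In particular $\phi$ is admissible.

\section{Phase transitions and phase coexistence}

We now state our main results. Each holds in every dimension $d\ge2$, and each remains true with ``smooth'' replaced by ``having a hard core, and bounded outside it''.

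\begin{theo}[First order transition]\label{main}
There exist a smooth admissible potential $\phi$ and $\beta_0<\infty$ with the following property. For every $\beta\ge\beta_0$, the function $z\mapsto p(\beta,z)$ fails to be differentiable at some $z_c(\beta)>0$. There are two stationary ergodic Gibbs point processes with parameters $(\beta,z_c(\beta))$ whose intensities are different.
\end{theo}

\begin{theo}[Any number of phases]\label{many}
For every $q\ge2$ there exist a smooth admissible potential and parameters $(\beta,z)$ admitting at least $q$ stationary ergodic Gibbs point processes with distinct laws.
\end{theo}

\begin{theo}[Singularity in the temperature]\label{temp}
There exist a smooth admissible potential, a number $\beta_c>0$ and a nonempty open interval $I\subset(0,\infty)$ such that, for every $\rho\in I$, the function $\beta\mapsto f(\beta,\rho)$ is finite and is not differentiable at $\beta_c$.
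\end{theo}

{\bf Remarks.} {\em (i) Comparison with \cite{OA}.} That paper obtains a singularity of the kind in Theorem \ref{temp} for $d=3$ and a bounded continuous radial potential with an algebraic tail. Theorem \ref{temp} replaces the tail by compact support and covers all $d\ge2$.

{\em (ii) Comparison with mixtures.} In \cite{Ru71,BKL,CCK,GH} the particles carry a type, and the interaction depends on it. Here all particles are identical, and the type is a property of clusters. No symmetry relates the two phases of Theorem \ref{main}. In the proof their intensities differ by a factor larger than $3/2$.

{\em (iii) Location of the transition.} The potential in Theorem \ref{main} has stability constant $1$, and the proof gives $\log z_c(\beta)=-\beta+O(1)$. For such a potential the Mayer series converges when $z\le c\,e^{-\beta}$ \cite{PY}. The transition thus occurs within a constant factor of the known radius of convergence.

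{\em (iv) Scope.} Our potentials are designed for the purpose, have many wells, and take negative values. We prove nothing about the Lennard-Jones, Strauss or hard sphere models. Whether a nonnegative pair potential of finite range can have a phase transition in $\R^d$ is not decided here.

\section{Proofs of main results}

In Subsection \ref{gas} we rewrite the particle system as a gas of molecules and state Proposition \ref{key}, from which all three theorems follow. Subsections \ref{contours}--\ref{coex} prove that proposition. The theorems are deduced in Subsections \ref{pf1} and \ref{pf2}.

Put $\alpha:=1/(100q)$. From now on $C$ denotes constants depending only on $d$ and $q$. We first take $K$ large in terms of $d$ and $q$, then construct $\phi$, and finally take $\beta$ large in terms of all these data.

\subsection{The gas of molecules}\label{gas}

Choose smooth functions $0\le W_\si\le1$, supported in $(0,D)$, with $W_\si=\binom{n_\si}2^{-1}$ on $\W_\si$ and $W_\si=0$ on $\W\setminus\W_\si$. Let $B_\si$ be as in Proposition \ref{tangent}. Then $B_\si\le\pi$, and $B_\si$ equals $1$ on molecules of type $\si$ and $0$ on other molecules. Let $P(\beta,\theta)$ be the pressure of the weights
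\begin{equation}\label{weight}
\exp\Big(-\beta\big(H(\X)+|\X|\big)+\theta_0|\X|+\sum_{\si=1}^q\theta_\si B_\si(\X)\Big).
\end{equation}
These are the Gibbs weights at activity $e^{\theta_0-\beta}$ of the potential
\begin{equation}\label{tilde}
\phi_{\beta,\theta}:=\phi-\beta^{-1}\sum_\si\theta_\si W_\si ,
\end{equation}
which is admissible for bounded $\theta$ and large $\beta$. We use the coordinates
$$\theta_0=\theta_0^*+\frac{u_0}{Kn_q},\qquad\theta_\si=\theta_\si^*+\frac{u_\si}K,\qquad u\in U:=[-10,10]^{q+1},$$
and put $L_\si(u):=u_\si+u_0n_\si/n_q$.

\begin{prop}\label{key}
For $K$ large and all sufficiently large $\beta$, there are continuous functions $\Phi_1,\dots,\Phi_q$ on $U$, satisfying $|\Phi_\si-K-L_\si|\le2\alpha$, with the following property. If $\Phi_1(u)=\dots=\Phi_q(u)$ at an interior point $u$, then $P(\beta,\cdot)$ has subgradients $\xi^1,\dots,\xi^q$ at the corresponding $\theta$ such that
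\begin{equation}\label{sub}
\Big|\frac{\xi_0^\si}{Kn_q}-\frac{n_\si}{n_q}\Big|\le2\alpha,\qquad\Big|\frac{\xi^\si_{\si'}}K-{\bf 1}_{\{\si=\si'\}}\Big|\le2\alpha\qquad(1\le\si,\si'\le q).
\end{equation}
\end{prop}

Split a configuration into the clusters which are molecules and the set $\zeta$ of all remaining points, which we call {\em loose}. Molecules and loose points are called {\em objects}. Let $\nu_\si$ be the restriction of $\LL$ to molecules of type $\si$, multiplied by the weight (\ref{weight}). Let $G(\zeta)$ be the weight (\ref{weight}) of $\zeta$ if no cluster of $\zeta$ is a molecule, and let $G(\zeta):=0$ otherwise. For two objects $a,a'$ which are not both loose, put
$$J(a,a'):={\bf 1}_{\{{\rm dist}(a,a')>D\}}\exp\Big(-\beta\sum_{x\in a,\,x'\in a'}\phi(|x-x'|)\Big)\in[0,1].$$
The splitting is unique. So integrating (\ref{weight}) against $\LL$ is the same as integrating $G(\zeta)\prod J(a,a')$ against the product of $\LL(d\zeta)$ and the Lebesgue--Poisson measures built on $\nu_1,\dots,\nu_q$.

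Identify $i\in\Z^d$ with the {\em block} $i+[0,1)^d$, and assign each object to the block containing its centroid. The product measure then factorizes over blocks. Two sites are {\em adjacent} if their $\ell^\infty$ distance is $1$, and connectedness refers to this relation. Put $r:=\lceil R\rceil+3$ and $\NN_i:=i+\{-r,\dots,r\}^d$. Objects in block $i$ do not interact with objects outside $\NN_i$.

For finite $\Lambda\subset\Z^d$, let $Z(\Lambda)$ be the above integral over objects in the blocks of $\Lambda$. For a cube $\Lambda$ it lies between the particle partition functions of a slightly smaller and a slightly larger cube. Hence $|\Lambda|^{-1}\log Z(\Lambda)\to P(\beta,\theta)$ along cubes.

The $\nu_\si$-mass of the molecules in one block is
$$a_\si=e^{n_\si\theta_0+\theta_\si}\int e^{-\beta(H(m)+n_\si)}\,\LL(dm),$$
the integral being over molecules of type $\si$ in that block. By (P1) this integral decreases to $v_\si(\epsilon_\si)$ as $\beta\to\infty$. So (\ref{tune}) gives $a_\si=(1+o(1))Ke^{L_\si(u)/K}$, where the $o(1)$ does not depend on $u$. Put $g_\si:=\log(e^{a_\si}-1)$. For $K$ and $\beta$ large,
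\begin{equation}\label{g}
|g_\si-K-L_\si|\le\alpha,\qquad\|\nabla_u(g_\si-L_\si)\|_\infty\le\alpha\qquad\text{on }U.
\end{equation}
We shall also let $u$ range over the complex polydisc $U_{\mathbb C}:=\{\max_j|u_j|\le12\}$. There $\nu_\si$ has total variation $|a_\si|\le K+25$ per block, and Lemma \ref{energy} gives
\begin{equation}\label{loose}
|G(\zeta)|\le\eps^{|\zeta|},\qquad\eps:=e^{-c\beta/2}.
\end{equation}
Finally, (R), (P3) and Lemma \ref{templ}(a) show that
\begin{equation}\label{unlike}
J(m,m')\le\kappa:=e^{-\beta}
\end{equation}
for molecules of different types in equal or adjacent blocks.

\subsection{Contours}\label{contours}

A block has {\em color} $\si$ if it contains at least one molecule of type $\si$ and no objects of any other kind. The configurations of color $\si$ in a block have mass $e^{g_\si}$. A {\em flaw} is a block without a color, or a pair of adjacent blocks with different colors. A site $i$ is {\em regular} if $\NN_i$ contains no flaw.

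Let $\chi_i\in[0,1]$ be the product of the factors $J(a,a')$ for which $i$ is the lexicographically first of the blocks of $a$ and $a'$. It depends only on the blocks in $\NN_i$. Put $F_i:=\chi_i-1$ if $i$ is regular, and $F_i:=\chi_i$ otherwise. Then
\begin{equation}\label{expand}
\prod_i\chi_i=\sum_X\prod_{i\in X}F_i,
\end{equation}
where $X$ runs over the sets containing all irregular sites.

For $\Lambda\subset\Z^d$, let $\partial\Lambda$ be the set of sites of $\Lambda$ adjacent to its complement. Let $\Lambda$ be a large cube and put $\Lambda':=\{i:\NN_i\subset\Lambda\setminus\partial\Lambda\}$. Regard the blocks outside $\Lambda$ as having color $\si$, and define
\begin{equation}\label{Zsig}
Z^\si(\Lambda):=\int{\bf 1}\{\text{all irregular sites lie in }\Lambda'\}\,G(\zeta)\prod_{i\in\Lambda'}\chi_i ,
\end{equation}
integrating over the blocks of $\Lambda$. The indicator says exactly that the outer $2r+1$ layers of $\Lambda$ have color $\si$.

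\begin{lemm}\label{bc}
The function $\log Z^\si(\Lambda)$ is convex in $u\in U$, and $|\Lambda|^{-1}\log Z^\si(\Lambda)\to P(\beta,\theta)$ as the cube $\Lambda$ grows.
\end{lemm}

{\em Proof.} The integral is a Laplace transform in $\theta$ of a positive measure, which gives convexity. Let $\Lambda_k$ be $\Lambda$ with $k$ outer layers removed. Dropping all factors $J$ which involve the outer layers gives $Z^\si(\Lambda)\le e^{g_\si|\Lambda\setminus\Lambda_{2r+1}|}Z(\Lambda_{2r+1})$. For a lower bound, put exactly one molecule in each block of $\Lambda\setminus\Lambda_{2r+1}$, with centroid in the central cube of side $1/2$, and leave the next $r$ layers empty. These molecules are more than $D$ apart, and $\phi$ is bounded on $(D,\infty)$. Hence $Z^\si(\Lambda)\ge e^{-C'|\partial\Lambda|}Z(\Lambda_{3r+1})$, with $C'$ independent of $\Lambda$. \qed

Insert (\ref{expand}) into (\ref{Zsig}). Give the spin $s_j=*$ to the sites of $\bigcup_{i\in X}\NN_i$. Every flaw is contained in this set. So each other site $j$ has a color, which we take as its spin $s_j$, and adjacent spins different from $*$ agree.

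Let $Y$ be a connected component of $\{s=*\}$. Then $Y=\bigcup_{i\in X\cap Y}\NN_i$. Given the spins, the requirement that $X$ contain all irregular sites is equivalent to the following two conditions on each $Y$:
\begin{itemize}
\item[(1)] a block of $Y$ adjacent to a site $j\notin Y$ has color $s_j$;
\item[(2)] every site $i$ such that $\NN_i$ contains a flaw lying in $Y$ belongs to $X\cap Y$.
\end{itemize}
For the necessity of (1), note that a block $l$ without a color belongs to $X$, so that $\NN_l$ lies in the same component as $l$. The same observation shows that loose points in different components do not interact, so $G$ factorizes over the components.

If $V$ is a component of the complement of a finite connected set $Y\subset\Z^d$, then $\partial V$ is connected \cite{Ti}. The spins on $\partial V$ therefore have a common color $\si(V)$. A {\em contour} $\gamma$ is a finite connected set $Y$, its {\em support}, together with a color $\si(V)$ for each component $V$ of $\Z^d\setminus Y$. Its {\em type} is the color of the unbounded component. The bounded components form its {\em interior} ${\rm int}\,\gamma$. We write $|\gamma|:=|Y|$. Then $|{\rm int}\,\gamma|\le|\gamma|^d$, and at most $C^n$ contours of size $n$ contain a given site. Define
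\begin{equation}\label{rho}
\varrho(\gamma):=\sum_{X:\ \bigcup_{i\in X}\NN_i=Y}\ \int{\bf 1}\{(1),(2)\}\,G(\zeta)\prod_{i\in X}F_i ,
\end{equation}
integrating over the blocks of $Y$. This weight is translation invariant. For real $u$ it is real, and it may be negative. We have shown that
\begin{equation}\label{spin}
Z^\si(\Lambda)=\sum_s\ \prod_{j\in\Lambda:\,s_j\ne*}e^{g_{s_j}}\prod_{\gamma\text{ contour of }s}\varrho(\gamma),
\end{equation}
where $s=\si$ outside $\Lambda\setminus\partial\Lambda$, and adjacent spins different from $*$ agree.

Call a finite set {\em simple} if its complement is connected. Interior components of contours are simple. We take (\ref{spin}) as the definition of $Z^\si(\Lambda)$ for all simple $\Lambda$.

\subsection{The Peierls estimate}

\begin{lemm}\label{peierls}
Put $\tau:=K/(6r+1)^d-C$, for a suitable constant $C$. For $K$ and $\beta$ large, and for all $u\in U$, all $j$ and all contours $\gamma$,
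$$|\varrho(\gamma)|\le e^{(K-\tau)|\gamma|},\qquad|\partial_{u_j}\varrho(\gamma)|\le e^{(K-\tau)|\gamma|}.$$
\end{lemm}

{\em Proof.} The weight is holomorphic in $u$. By Cauchy's estimate it suffices to prove the first bound on $U_{\mathbb C}$.

On each block define a positive measure $\mu$ as follows. Replace each $\nu_\si$ by its absolute value, give each loose point the weight $\eps$, and insert a factor $\kappa$ if the block contains molecules of two different types. Take $\beta$ so large that $\eps$ and $\kappa e^{q(K+25)}$ are at most $e^{-2K}$. Then each color has $\mu$-mass at most $e^{K+25}$. The configurations without a color are empty, or contain a loose point, or contain two types of molecule. Their total mass is at most $2$. So $\mu$ has total mass at most $Ce^K$.

Fix $X$ in (\ref{rho}). Choose a maximal subset $X'\subset X$ for which the sets $\NN_i$, $i\in X'$, are disjoint. Every site of $Y$ is within distance $3r$ of $X'$, so $|X'|\ge|Y|/(6r+1)^d$. For $i\in X'$ put
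$$E_i:=\begin{cases}1-\chi_i&\text{if $i$ is regular,}\\ 1&\text{if $\NN_i$ contains a block without a color,}\\ \kappa&\text{otherwise.}\end{cases}$$
We claim that the integral in (\ref{rho}) is at most $\int\prod_{i\in X'}E_i\,d\mu^{\otimes Y}$ in absolute value. Indeed, $|F_i|\le1$ for all $i$, and (\ref{loose}) accounts for $G$. A block $l$ containing two types is irregular, so $l\in X$ and $F_l=\chi_l$. By (\ref{unlike}), $\chi_l$ contains a factor $J\le\kappa$. The same applies to the first of two adjacent blocks with different colors. All the factors $J$ used in this way are distinct, and the claim follows.

Suppose $i$ is regular. Then $1-\chi_i$ is at most the number of pairs of molecules, one in block $i$ and one in $\NN_i$, which have two points at a distance in $S$. These molecules have the same type. By Lemma \ref{templ}(b) and translation invariance, such pairs have $|\nu_\si|\otimes|\nu_\si|$-mass at most $(K+25)^2\eta$. Adding the three cases in the definition of $E_i$, we obtain
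$$\int E_i\,d\mu^{\otimes\NN_i}\le(Ce^K)^{|\NN_i|}\,C\,\big(K^2\eta+e^{-K}+\kappa\big).$$
Since $\eta=e^{-2K}$, the right side is at most $(Ce^K)^{|\NN_i|}e^{-K}$ after increasing $C$. The sets $\NN_i$, $i\in X'$, are disjoint, and there are at most $2^{|Y|}$ choices of $X$. Hence $|\varrho(\gamma)|\le(2Ce^K)^{|Y|}e^{-K|Y|/(6r+1)^d}$. \qed

\subsection{Proof of Proposition \ref{key}}\label{coex}

Given real translation invariant weights $w$ on the contours of type $\si$, put
$$\Xi(\Lambda;w):=\sum_\Gamma\prod_{\gamma\in\Gamma}w(\gamma).$$
The sum is over families of contours of type $\si$ whose supports lie in $\Lambda\setminus\partial\Lambda$ and are pairwise disjoint and non-adjacent. We use the following form of the cluster expansion \cite{KP}; see also \cite[Chapters 5 and 7]{FV}. If $\tau$ is large in terms of $d$ and $q$, and $|w(\gamma)|\le e^{-\tau|\gamma|/2}$ for all $\gamma$, then $\Xi(\Lambda;w)>0$ and
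\begin{equation}\label{KP}
\big|\log\Xi(\Lambda;w)-\psi(w)|\Lambda|\big|\le|\partial\Lambda|,\qquad\Big|\frac{\partial\log\Xi(\Lambda;w)}{\partial w(\gamma)}\Big|\le e^{|\gamma|}.
\end{equation}
Here $|\psi(w)|\le\alpha$, and $\psi$ is continuous under pointwise convergence of such weights. We take $K$ so large that this applies to the $\tau$ of Lemma \ref{peierls}, and that $\sum_{\gamma\ni0}e^{(1-\tau/2)|\gamma|}\le\alpha$.

Sum (\ref{spin}) over the external contours, and iterate inside their interiors. This gives the usual identity
\begin{equation}\label{poly}
Z^\si(\Lambda)=e^{g_\si|\Lambda|}\,\Xi(\Lambda;w^\si),\qquad w^\si(\gamma):=\varrho(\gamma)e^{-g_\si|\gamma|}\prod_V\frac{Z^{\si(V)}(V)}{Z^\si(V)},
\end{equation}
where $V$ runs over the interior components of $\gamma$. It is valid whenever the denominators are nonzero.

{\em Truncated weights.} We define $\hat w^\si(\gamma)$ for all $\si$ by induction on $|{\rm int}\,\gamma|$. In the formula for $w^\si(\gamma)$, replace each $Z^{\si'}(V)$ by
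$$\hat Z^{\si'}(V):=e^{g_{\si'}|V|}\,\Xi(V;\hat w^{\si'}),$$
and let $\hat w^\si(\gamma)$ be the nearest point of $[-e^{-\tau|\gamma|/2},e^{-\tau|\gamma|/2}]$ to the result. Only contours with smaller interiors enter $\hat Z^{\si'}(V)$, and this quantity is positive. So the weights are well defined and continuous in $u$. Put
$$\Phi_\si:=g_\si+\psi(\hat w^\si).$$
These functions are continuous, and $|\Phi_\si-K-L_\si|\le2\alpha$ by (\ref{g}).

{\em No truncation at a coexistence point.} Let $u$ be an interior point at which all $\Phi_\si$ are equal. By (\ref{KP}),
$$\prod_V\frac{\hat Z^{\si(V)}(V)}{\hat Z^\si(V)}\le\exp\Big(2\sum_V|\partial V|\Big)\le e^{2\cdot3^d|\gamma|}.$$
Since $g_\si\ge K-21$, Lemma \ref{peierls} bounds each weight, before truncation, by $e^{(C-\tau)|\gamma|}$ in absolute value. This is strictly less than $e^{-\tau|\gamma|/2}$. A given simple $\Lambda$ contains only finitely many contours. By continuity, none of their weights is truncated in some neighborhood of $u$. Induction in (\ref{poly}) shows that in this neighborhood $\hat w^\si=w^\si$ on these contours, and $\hat Z^\si(\Lambda)=Z^\si(\Lambda)$.

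{\em Derivatives.} We show by induction on $|\Lambda|$ that, at this point $u$,
\begin{equation}\label{der}
\big|\partial_{u_j}\log Z^\si(\Lambda)-|\Lambda|\,\partial_{u_j}g_\si\big|\le\alpha|\Lambda|
\end{equation}
for all $\si$, all $j$ and all simple $\Lambda$. By (\ref{g}), $|\partial_{u_j}g_\si|\le2$. So the induction hypothesis gives $|\partial_{u_j}\log Z^{\si'}(V)|\le3|V|$ for the interior components $V$ of contours in $\Lambda$. Differentiating $w^\si(\gamma)$ and using Lemma \ref{peierls}, we get
$$|\partial_{u_j}w^\si(\gamma)|\le e^{(C-\tau)|\gamma|}\big(1+2|\gamma|+6|\gamma|^d\big)\le e^{-\tau|\gamma|/2}$$
for large $\tau$. By (\ref{KP}), the left side of (\ref{der}) is at most $|\Lambda|\sum_{\gamma\ni0}e^{(1-\tau/2)|\gamma|}\le\alpha|\Lambda|$. This completes the induction.

Now let $\Lambda$ run through growing cubes. By Lemma \ref{bc}, every limit point of $|\Lambda|^{-1}\nabla_u\log Z^\si(\Lambda)$ is a subgradient of $P$ in the variables $u$. By (\ref{g}) and (\ref{der}), it is within $2\alpha$ of $\nabla L_\si$ in each coordinate. In the variables $\theta$ this is (\ref{sub}). \qed

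\subsection{Proof of Theorems \ref{main} and \ref{many}}\label{pf1}

For Theorem \ref{main} take $q=2$ and $\theta_1^*=\theta_2^*=0$, and restrict to the line $u=(u_0,0,0)$. On this line $\phi_{\beta,\theta}=\phi$, and $P(\beta,\theta)=p(\beta,e^{\theta_0-\beta})$. Moreover, $\Phi_2-\Phi_1$ is within $4\alpha$ of $u_0(1-n_1/n_2)$, and $n_1/n_2\le1/2$. So $\Phi_2-\Phi_1$ vanishes at some $u_0\in(-1,1)$. Put $z_c(\beta):=e^{\theta_0-\beta}$ for this value of $u_0$.

By Proposition \ref{key}, the pressure, as a function of $\log z$, has two subgradients at this point with
$$\xi_0^1\le0.51\,Kn_2,\qquad\xi_0^2\ge0.99\,Kn_2.$$
It is therefore not differentiable there. By Proposition \ref{tangent}, both numbers are intensities of stationary Gibbs processes. The ergodic decomposition gives two ergodic ones with different intensities. The potential $\phi$ does not depend on $\beta$, and the argument applies to every large $\beta$. \qed

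For Theorem \ref{many} take any $\theta_1^*,\dots,\theta_q^*$, fix a large $\beta$, and set $u_0=0$. The continuous map $(u_\si)_\si\mapsto(u_\si-\Phi_\si(u)+K)_\si$ sends $[-1,1]^q$ into itself. By Brouwer's theorem it has a fixed point. Thus
\begin{equation}\label{fix}
\Phi_1(u)=\dots=\Phi_q(u)=K\quad\text{for some $u$ with $u_0=0$ and all }|u_\si|\le1.
\end{equation}
Consider the smooth admissible potential $\phi_{\beta,\theta}$ at the activity $e^{\theta_0-\beta}$. Propositions \ref{tangent} and \ref{key} give $q$ stationary Gibbs processes for which the mean densities of $B_1,\dots,B_q$ form the matrix $(\xi^\si_{\si'})$. By (\ref{sub}) this matrix is strictly diagonally dominant. The $q$ laws are therefore linearly independent, and so they cannot all be mixtures of fewer than $q$ ergodic laws. \qed

\subsection{Proof of Theorem \ref{temp}}\label{pf2}

Take $q=3$ and $(\theta_1^*,\theta_2^*,\theta_3^*)=(1,0,0)$. For large $\beta$ choose $\theta$ as in (\ref{fix}).

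The function $P$ is jointly convex in $(\beta,\theta)$. So each $\xi^\si$ extends to a subgradient $(b^\si,\xi^\si)$ in these variables \cite[Theorem 23.9]{Ro}. Since $H+|\X|\ge0$, the function $P\ge0$ is nonincreasing in $\beta$. It therefore converges as $\beta\to\infty$, and by convexity in $\theta$ the convergence is locally uniform. Hence
\begin{equation}\label{small}
0\le-\beta b^\si\le2\,[P(\beta/2,\theta)-P(\beta,\theta)]\le1
\end{equation}
once $\beta$ is large. Fix such a $\beta$ and call it $\beta_c$.

From now on use the potential $\phi_{\beta_c,\theta}$. Its pressure at inverse temperature $t\beta_c$ and activity $e^{a-t\beta_c}$ is the convex function
$$\tilde p(t,a):=P(t\beta_c,a,t\theta_1,t\theta_2,t\theta_3).$$
At $(1,\theta_0)$ this function has the three subgradients
$$\Big(\beta_cb^\si+\sum_{\si'=1}^3\theta_{\si'}\xi^\si_{\si'},\ \xi_0^\si\Big),\qquad\si=1,2,3.$$
Divide their first coordinates by $K$ and their second coordinates by $Kn_3$. By (\ref{sub}), (\ref{fix}) and (\ref{small}), for large $K$ the resulting points are within $1/50$, in each coordinate, of
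$$(1,n_1/n_3),\qquad(0,n_2/n_3),\qquad(0,1).$$
Since $n_1,n_2\le n_3/2$, they are not collinear. So the subdifferential of $\tilde p$ at $(1,\theta_0)$ contains a nondegenerate triangle. Let $I$ be the interior of the projection of this triangle on the second axis. Its points lie strictly between intensities of Gibbs processes, so they are positive and below close packing.

Fix $\rho\in I$. There are two different numbers $s$ for which $(s,\rho)$ is a subgradient. For each of them, (\ref{ens}) gives
\begin{align*}
-t\beta_cf(t\beta_c,\rho)-\rho t\beta_c&=\inf_a\,[\,\tilde p(t,a)-\rho a\,]\\
&\ge\tilde p(1,\theta_0)-\rho\theta_0+s(t-1),
\end{align*}
with equality at $t=1$. The left side is thus finite for all $t>0$, and it has two different supporting lines at $t=1$. Hence $f(\cdot,\rho)$ is not differentiable at $\beta_c$. \qed

\section{Applications to limit theorems}

Let $\phi$ be the hard core version of the potential in Theorem \ref{main}. It is radial and has finite range, and the energy cost of adding a point is bounded below. It therefore belongs to the pair potential examples of \cite{SY}. For small $z$, the results of that paper give a law of large numbers with a deterministic limit, volume order variances and Gaussian fluctuations for exponentially stabilizing functionals. We show that some restriction on $z$ is necessary, already for the number $N_\la$ of points in $Q_\la$.

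\begin{coro}
Fix $\beta\ge\beta_0$.
\begin{itemize}
\item[(i)] There is a stationary Gibbs process with parameters $(\beta,z_c(\beta))$ for which $\la^{-1}N_\la$ converges to a nonconstant random variable, and $\liminf_{\la\to\infty}\la^{-2}\Var[N_\la]>0$.
\item[(ii)] There are activities $z_\la\to z_c(\beta)$ such that the Gibbs processes in $Q_\la$ with empty boundary condition and parameters $(\beta,z_\la)$ satisfy $\la^{-1}\Var[N_\la]\to\infty$.
\end{itemize}
\end{coro}

{\em Proof.} For (i), take the equal mixture of the two processes in Theorem \ref{main} and apply the ergodic theorem. For (ii), the finite volume pressure is convex in $\log z$, has second derivative $\la^{-1}\Var[N_\la]$, and converges to $p$. Let $\Delta>0$ be the jump of the derivative of $p$ at $\log z_c$. For each $h>0$, the integral of the second derivative over $|\log z-\log z_c|\le h$ has lower limit at least $\Delta$. So its maximum on this interval exceeds $\Delta/(4h)$ for large $\la$. Now let $h$ tend to $0$ slowly. \qed

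\end{document}
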